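# The minimal control time for Grushin equations and for the CR sphere, from general control regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimal time of null controllability of the Grushin equation from every open set whose cusps are at most polynomial. No connectedness or product structure is assumed. The result allows every degeneracy exponent, and an interior inverse-square potential with any self-adjoint condition coupling the two sides. We also show that, for the sub-Riemannian heat equation on odd-dimensional spheres, the minimal time is governed by a polynomial hull.

## 1. Results

Let $L$ be self-adjoint and bounded below on $L^2(M)$, and let $\omega\subset M$ be open and nonempty. Null controllability of $\partial_tu+Lu=1_\omega v$ in time $T$ is equivalent to
$$\|e^{-TL}f\|\le C\|e^{-tL}f\|_{L^2((0,T)\times\omega)}\quad\text{for all }f.\tag{1}$$
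Let $T_*(\omega)\in[0,\infty]$ be the infimum of the times $T$ for which (1) holds.

### 1.1 Grushin equations

Let $Y$ be a compact connected smooth Riemannian manifold, with Dirichlet conditions if it has a boundary. The main examples are an interval and a circle. For $\gamma>0$ and $0<\nu<1$, consider on $M=(-1,1)\times Y$
$$L=A-|x|^{2\gamma}\Delta_Y,\qquad A=-\partial_x^2+\frac{\nu^2-1/4}{x^2}.$$
Functions in the maximal domain of $A$ satisfy (see [M])
$$\phi(\pm x)=c_1^\pm x^{1/2+\nu}+c_2^\pm x^{1/2-\nu}+o(x^{3/2}),\qquad x\downarrow0 .$$
We impose $\phi(\pm1)=0$ and any self-adjoint *transmission condition*: $(c_1^-,c_2^-)$ is the image of $(c_1^+,c_2^+)$ under a fixed invertible matrix. This includes Morancey's extension [M] and the bridging extension [BP]. For $\nu=\frac12$ it includes the classical Grushin operator.

Define
$$b(\omega)=\sup_{y\in Y}\ \inf\{|x|:(x,y)\in\overline\omega\}\in[0,1]\cup\{\infty\},$$
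where the closure is taken in $[-1,1]\times Y$.

Call $\omega$ *tame* if there is $N$ such that, for all small $\rho$, every point of $\overline\omega$ is within distance $\rho$ of the centre of a ball of radius $\rho^N$ contained in $\omega$. Finite unions of Lipschitz or Hölder domains are tame, and so are semialgebraic open subsets of a rectangle.

**Theorem A.**

1. If $\gamma<1$, then $T_*(\omega)=0$ for every nonempty open $\omega$.
2. If $\gamma=1$ and $\omega$ is tame, then
$$T_*(\omega)=\frac{b(\omega)^2}{4(1-\nu)}.$$
3. If $\gamma>1$ and $\omega$ is tame, then $T_*(\omega)=0$ when $b(\omega)=0$, and $T_*(\omega)=\infty$ otherwise.

In particular, the classical Grushin equation is null controllable in some time from a tame set if and only if $\overline\omega$ meets every horizontal line. The minimal time is then $b(\omega)^2/2$.

**Previous results without potential.**

- Beauchard, Cannarsa and Guglielmi [BCG] discovered the three regimes in $\gamma$. The exact time for vertical strips is due to [BMM, BDE, ABM].
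- For $\gamma=1$, Koenig [K] and Duprez–Koenig [DK] proved $T_*\ge b^2/2$. The upper bound in [DK], generalized by Dardé–Koenig–Royer [DKR], needs a path in $\omega$ crossing the whole domain, and does not always match. Disconnected regions, pinched regions and regions with a "cave" are listed as open in [DK, §4].
- Boulard, Hayat and Trélat [BHT] found the exact time for exteriors of thin collars on almost-Riemannian surfaces with locally analytic coefficients. For more general sets their two bounds differ. In the flat model, their upper bound needs one value of $|x|$ to be observed at every $y$.

**Previous results with potential.**

- Morancey [M] proved approximate controllability across the singularity and asked about null controllability. Lissy and Lourme [LL] answered this for the one-dimensional heat equation.
- Vanlaere [V1, V2] treated Friedrichs realizations with a singularity that does not separate the domain. For $\gamma=1$ and product regions $\omega_x\times Y$, he obtained the time $\operatorname{dist}(0,\omega_x)^2/(4(1+\nu))$.

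**What is new.** Theorem A answers Morancey's question, with the exact time. Already for the classical equation, it proves that the Duprez–Koenig lower bound is sharp for all tame regions, including their three open configurations. We do not decide controllability at $T=T_*$, and we do not treat the nonseparable coefficients of [BHT].

The lower bounds in Theorem A hold for all open sets. So does the upper bound in part 2, if $\overline\omega$ is replaced by $\omega$ in the definition of $b$. Some regularity is necessary for the exact formula (see the end of §5).

### 1.2 The CR sphere

Let $M=S^{2n+1}\subset\mathbb C^{n+1}$ with $n\ge1$. Let $Z$ generate the rotations $z\mapsto e^{is}z$, and let $L=-\Delta_M+Z^2$ be the sub-Laplacian.

For a nonempty compact $E\subset M$, let $r(E)\in[0,1]$ be the largest $r$ such that
$$\max_{|z|\le r}|F|\le\max_{[0,1]E}|F|\quad\text{for all holomorphic polynomials }F.$$
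Thus $r(E)$ is the radius of the largest ball centred at $0$ in the polynomial hull of the cone $[0,1]E$.

**Theorem B.** For every nonempty open $\omega\subset S^{2n+1}$,
$$\frac1{2n}\log\frac1{r(\overline\omega)}\ \le\ T_*(\omega)\ \le\inf_{E\subset\omega\text{ compact}}\frac1{2n}\log\frac1{r(E)}.$$
If $\psi$ is continuous and $\omega=\{\psi<s\}$, the two bounds agree for all but countably many $s>\min\psi$.

The last assertion follows from the first, because $s\mapsto r(\{\psi\le s\})$ is monotone.

The earlier results for contact heat equations [BC, BDE] concern the Heisenberg group and regions invariant in the central direction. I know of no previous characterization without such invariance.

**Examples.** Let $g$ be a nonconstant holomorphic polynomial with $g(0)=0$.

- Every neighbourhood of $\{g=0\}\cap M$ has $T_*<\infty$, by the maximum principle on the level sets of $g$. This covers thin tubes around the trefoil $\{z_1^2=z_2^3\}\subset S^3$.
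- If $g$ is homogeneous of degree $m$ and $\max_M|g|=1$, then $T_*(\{|g|<s\})=\log(1/s)/(2nm)$ for $0<s<1$.
- If $g$ is homogeneous and $\operatorname{Re}g\ge0$ on $\omega$, then $T_*=\infty$, as one sees by approximating $e^{-g}$. This covers a hemisphere, and thin tubes around $S^3\cap\mathbb R^2$.

### 1.3 Method and standard tools

The operator that recovers the Cauchy data at $x=0$ from an observation at $x\ne0$ is nonlocal in $y$. We interpolate it, as a function of $-\Delta_Y$, at nodes that follow the lowest branches of the joint spectrum. The interpolating polynomial is a differential operator in $y$, so different pieces of $\omega$ can be used independently. The interpolation error is absorbed in a weighted norm.

The absorption is a variant of the Lebeau–Robbiano method [LR]. The link between ground states and holomorphic functions is Koenig's [K]. Sideways energy estimates for Grushin equations appear in [BMM], and a splitting into slow and fast transverse modes appears in [BHT].

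Put $\Xi=(-\Delta_Y)^{1/2}$. We use three standard facts.

**(F1)** The operator $\cos(s\Xi)$ moves supports by at most $|s|$. Hence, if $F$ is even, integrable on $\mathbb R$, and entire of exponential type $\le r$, then $F(\Xi)$ moves supports by at most $r$.

**(F2)** [LR, JL] If $J\subset Y$ is open and nonempty and $v=1_{\Xi\le s}v$, then $\|v\|\le Ce^{Cs}\|v\|_{L^2(J)}$.

**(F3)** Let $h$ be holomorphic near the convex hull of $z_1,\dots,z_d,z$, with repetitions allowed. Its interpolating polynomial
$$Q(z)=\sum_{l<d}h[z_1,\dots,z_{l+1}]\prod_{i\le l}(z-z_i)$$
satisfies $h(z)-Q(z)=h[z_1,\dots,z_d,z]\prod_{i\le d}(z-z_i)$. A divided difference of order $l$ is an average of $h^{(l)}/l!$ over the convex hull of its nodes (Hermite–Genocchi), and it is holomorphic in the nodes.

## 2. An observability criterion

Let $L$ be bounded below with compact resolvent, and let $\Xi\ge0$ share an orthonormal eigenbasis with $L$. We write $(\lambda,\xi)$ for joint eigenvalues and identify functions of $(\lambda,\xi)$ with operators. From now on $f$ is a finite combination of basis vectors; it suffices to prove (1) for such $f$. Put
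$$\mathcal O(f)=\|e^{-tL}f\|_{L^2((0,T)\times\omega)}+\|e^{-TL}f\|.$$

Fix $a\ge0$ and $0<\eta\le1/20$. For a large integer $\Lambda$, set
$$\delta=(1-\eta)\Lambda^{-\eta},\quad R=\Lambda^{1-2\eta},\quad K=\lceil\Lambda^{4\eta}\rceil,\quad\Lambda'=\Lambda^{1+\eta},\quad\Pi=1_{[\Lambda,\Lambda+1)}(L),$$
$$W=\begin{cases}e^{-a\xi-\delta\lambda},&\lambda\le\Lambda',\\ e^{-a\xi-\delta\lambda/2},&\lambda>\Lambda'.\end{cases}$$
Constants never depend on $\Lambda$ or $f$. Note that $K^2+\Lambda'^{2/3}=o(R)$ and $\delta K\to\infty$. For any fixed $C$ and large $\Lambda$,
$$\lambda^{CR}e^{C\lambda/K-\delta\lambda/2}\le e^{-\Lambda/3}\qquad(\lambda>\Lambda').\tag{2}$$

**Proposition 1.** Assume that no eigenfunction of $L$ vanishes on $\omega$, and that $a\Xi\le T'L+C$ for some $0<T'<T$. Assume also that, for all large $\Lambda$ and all $f$,
$$\|\Pi Wf\|\le\Lambda^{CR}\mathcal O(f)+\Lambda^{-1}\|Wf\|.\tag{3}$$
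Then (1) holds.

*Proof.* Let $w=\exp(-a\xi-\max(\lambda,0)^{1-\eta})$, which does not depend on $\Lambda$. By concavity, $\lambda^{1-\eta}\le\eta\Lambda^{1-\eta}+\delta\lambda$ for $\lambda\ge0$, with defect at most $1$ on $[\Lambda,\Lambda+1)$. Also $\lambda^{1-\eta}\le\delta\lambda/2$ for $\lambda>\Lambda'$.

Hence $e^{-\eta\Lambda^{1-\eta}}W\le w$ on the spectrum, and the reverse inequality holds up to a factor $e$ on the range of $\Pi$. Since $R\log\Lambda=o(\Lambda^{1-\eta})$, (3) gives
$$\|\Pi wf\|\le3\Lambda^{-1}\big(\mathcal O(f)+\|wf\|\big).$$
Square and sum over $\Lambda\ge\Lambda_0$. For large $\Lambda_0$ the terms $\|wf\|$ are absorbed. The modes below $\Lambda_0$ are bounded by $C\|e^{-TL}f\|$. So, for $T'<T''<T$,
$$\|e^{-T''L}f\|\le C\|wf\|\le C\mathcal O(f).$$

If (1) fails, choose $f_k$ with $\|e^{-TL}f_k\|=1$ and observations tending to $0$. A subsequence of $e^{-T''L}f_k$ converges weakly to some $g$. Since $e^{-(T-T'')L}$ is compact, $g\ne0$. We have $e^{-tL}g=0$ on $\omega$ for $0<t<T-T''$, hence for all $t>0$ by analyticity. Letting $t\to\infty$ shows that the lowest nonzero eigencomponent of $g$ vanishes on $\omega$, a contradiction. ∎

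## 3. The one-dimensional operators

In §§3–5, $L$ is the Grushin operator. It is the direct sum of the operators $A_\xi=A+\xi^2|x|^{2\gamma}$ over the eigenvalues $\xi$ of $\Xi$. Put $\mu=2-2\nu$.

Identify $\phi$ with $(\phi(x),\phi(-x))$, $0<x<1$, and put $c_i=(c_i^+,c_i^-)$. The boundary form at $0$ is a multiple of $\langle c_1,\tilde c_2\rangle-\langle c_2,\tilde c_1\rangle$. So the self-adjoint condition reads $c_1-ic_2=U(c_1+ic_2)$ with $U$ unitary. Diagonalizing $U$ gives
$$A_\xi\cong A_\xi^{\beta_1}\oplus A_\xi^{\beta_2}.$$
Here $A_\xi^\beta$ acts on $(0,1)$ with the condition $c_1=\beta c_2$, where $\beta\in\mathbb R\cup\{\infty\}$. At least one $\beta_i$ is finite, since $c_2^+=c_2^-=0$ is not a transmission condition.

**Lemma 2.**

(a) For $\xi\ge0$, the $k$-th eigenvalue of $A_\xi$ is at least $c(k^2+\xi^{2/(1+\gamma)})-C$.

(b) Let $\theta<\pi/2$. On $\{|\arg\xi|<\theta,\ |\xi|>C_\theta\}$ there are a holomorphic function $\lambda(\xi)$ and a bounded holomorphic family of rank-one projections $P(\xi)$ with
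$$A_\xi P(\xi)=\lambda(\xi)P(\xi),\qquad\lambda(\xi)\sim e_\gamma\,\xi^{2/(1+\gamma)}.$$
Here $e_\gamma>0$ and $e_1=\mu$.

(c) Let $0<\ell<1$ and $\kappa<\ell^{1+\gamma}/(1+\gamma)$. For large real $\xi$, normalized eigenfunctions of $A_\xi$ with $\lambda\le\xi^{3/2}$ satisfy $\|\phi\|_{H^1(|x|>\ell)}\le e^{-\kappa\xi}$.

(d) Let $\gamma=1$. There are numbers $\mu_j\ge\mu$ and functions $\xi_j(\lambda)$, $j\ge1$, holomorphic on a common half-plane $\operatorname{Re}\lambda>C$ and positive for real $\lambda$, such that
$$\lambda/\xi_j(\lambda)=\mu_j+O(|\lambda|^{-\nu})\quad\text{uniformly in }j.$$
There is $c_0>0$ such that, for large real $\xi$, every eigenvalue $\lambda\le\xi^{3/2}$ of $A_\xi$ satisfies
$$|\xi-\xi_j(\lambda)|\le e^{-c_0\xi}\quad\text{for some }j\le3+\lambda/(2\xi).$$

*Proof.* Let $\mathcal H=L^2(\mathbb R_+,x^{1-2\nu}dx)$, and let $V$ be the space with squared norm $\|g'\|_{\mathcal H}^2+\|x^\gamma g\|_{\mathcal H}^2$. Since
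$$|g(x)-g(x')|\le C|x^{2\nu}-x'^{2\nu}|^{1/2}\|g'\|_{\mathcal H},$$
the trace $g(0)$ is continuous on $V$, and $V$ embeds compactly in $\mathcal H$.

Substitute $\phi=x^{1/2-\nu}g$ and dilate by $s=|\xi|^{1/(1+\gamma)}$. With $\vartheta=\arg\xi$, the operator $s^{-2}A_\xi^\beta$ then has the form
$$\|g'\|_{\mathcal H}^2+e^{2i\vartheta}\|x^\gamma g\|_{\mathcal H}^2+2\nu\beta s^{-2\nu}|g(0)|^2\tag{4}$$
on $V_s=\{g\in V:g=0\text{ on }[s,\infty)\}$. For $\beta=\infty$, the last term is replaced by the constraint $g(0)=0$.

(a) The bound in $\xi$ follows from (4). On the subspace $g(0)=0$, which has codimension at most one, Hardy's inequality bounds the form of $A_0^\beta$ below by $c\|\phi'\|_{L^2}^2$. Min–max gives the bound in $k$.

(b) Take $\beta$ finite. After multiplication by $e^{-i\vartheta}$, the forms (4) are uniformly coercive for large $s$, and $\bigcup_sV_s$ is dense in $V$. Let $H(z)$ be the operator with form $\|g'\|_{\mathcal H}^2+z\|x^\gamma g\|_{\mathcal H}^2$ on $V$. By Céa's lemma, the solution operators of (4) converge strongly from $V^*$ to $V$ to $H(e^{2i\vartheta})^{-1}$, uniformly for $|\vartheta|\le\theta$. By compactness of the embedding, they converge in norm on $\mathcal H$.

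The compact operators $z^{1/(1+\gamma)}H(z)^{-1}$ are holomorphic in $z\notin(-\infty,0]$, and dilations make them unitarily equivalent along each ray. Their nonzero eigenvalues and algebraic multiplicities are therefore constant, as in [AC]. The lowest eigenvalue $e_\gamma$ of the Sturm–Liouville operator $H(1)$ is simple. For $\gamma=1$, the positive eigenfunction $e^{-x^2/2}$ gives $e_1=\mu$. We take for $P(\xi)$ the Riesz projection of $\xi^{2/(1+\gamma)}(A^\beta_\xi)^{-1}$ on a small circle around $1/e_\gamma$.

(c) Let $\psi$ be even and continuous, zero on $[-\epsilon,\epsilon]$, with $\psi'=(1-\epsilon)\xi x^\gamma$ for $x>\epsilon$. Test the equation against $e^{2\psi}\phi$. Since $A\ge-C$,
$$\int(\xi^2|x|^{2\gamma}-\psi'^2-\lambda-C)e^{2\psi}|\phi|^2\le0.$$
So $\int_{|x|>\epsilon}e^{2\psi}|\phi|^2\le1$ for large $\xi$. Take $\epsilon$ small, and use the equation to bound $\phi'$.

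(d) By (c), cutting off an eigenfunction of $A^\beta_\xi$ near $x=1$ gives a quasimode for the same operator on $(0,\infty)$. That operator thus has an eigenvalue $\tilde\lambda=\lambda+O(e^{-c\xi})$. Write $\tilde\lambda/\xi=4s+\mu$.

The solution that is square integrable at infinity is
$$x^{1/2+\nu}e^{-\xi x^2/2}\,\mathsf U(\nu-s,1+\nu,\xi x^2),$$
where $\mathsf U$ is Tricomi's function. Its connection formula gives
$$c_1=\frac{\Gamma(-\nu)}{\Gamma(-s)},\qquad c_2=\xi^{-\nu}\frac{\Gamma(\nu)}{\Gamma(\nu-s)}.$$
If $\beta=\infty$, then $\tilde\lambda/\xi=4k+2+2\nu$ for an integer $k\ge0$. We use the branches $\lambda/(4k+2+2\nu)$.

If $\beta$ is finite, put $\beta'=\beta\Gamma(\nu)/\Gamma(-\nu)$. The eigenvalue equation is
$$\Phi(s):=\frac{\Gamma(\nu-s)}{\Gamma(-s)}=\frac{\sin\pi s}{\sin\pi(s-\nu)}\,\frac{\Gamma(1+s)}{\Gamma(1+s-\nu)}=\beta'\xi^{-\nu}.$$
On the real line, $|\Phi|$ is bounded below at any fixed distance from the nonnegative integers. So $s=k+o(1)$ for an integer $k\ge0$, uniformly as $\xi\to\infty$.

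The functions $\Psi_k(\sigma)=\Phi(k+\sigma)(4k+4\sigma+\mu)^{-\nu}$ are holomorphic in a common disc and have a simple zero at $0$. As $k\to\infty$ they converge uniformly to $4^{-\nu}\sin(\pi\sigma)/\sin\pi(\sigma-\nu)$, which also has a simple zero. So they are injective on a common smaller disc. Their inverses $\sigma_k$ are defined on a common disc, are real on the real axis, and satisfy $|\sigma_k(w)|\le C|w|$.

The equation reads $\Psi_k(s-k)=\beta'\tilde\lambda^{-\nu}$. We therefore use the branches
$$\frac{\lambda}{4k+\mu+4\sigma_k(\beta'\lambda^{-\nu})}.$$
Give the $k$-th branch of $\beta_i$ the index $j=2k+i$. Then $\xi=\xi_j(\tilde\lambda)$ with $j\le3+\lambda/(2\xi)$. Finally, $|\xi_j'|\le C$ for large real arguments by Cauchy's estimate. ∎

Now consider, for $\lambda,z\in\mathbb C$, the solutions of
$$-\phi''+\big((\nu^2-\tfrac14)x^{-2}+z|x|^{2\gamma}-\lambda\big)\phi=0\tag{5}$$
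that satisfy the transmission condition, with no condition at $\pm1$. Their Cauchy data are $\mathcal B\phi=(c_1^+,c_2^+)\in\mathbb C^2$.

**Lemma 3.** The solution is determined by $\mathcal B\phi$ and is entire in $(\lambda,z)$. For $\ell>0$ and $0<|x|<\min(\ell,1)$,
$$|\phi(x)|+|x\phi'(x)|\le\mathcal M\,|x|^{1/2-\nu}|\mathcal B\phi|,\qquad\mathcal M=\exp\Big(C\sqrt{1+|\lambda|+|z|\ell^{2\gamma}}\Big).$$
If $\gamma=1$, one may instead take
$$\mathcal M=\exp\Big(\tfrac{\ell^2}2|\operatorname{Re}\sqrt z|+C\sqrt{1+|\lambda|+|z|^{1/2}}\Big).$$
For each interval $I\subset(-\ell,\ell)\cap(-1,1)$ there is an entire family of operators $\mathcal T_I(\lambda,z):L^2(I)\to\mathbb C^2$ such that $\mathcal T_I\phi=\mathcal B\phi$ for these solutions, and $\|\mathcal T_I\|\le C|I|^{-C}\mathcal M$.

*Proof.* Since the transmission matrix is invertible, it suffices to consider $x>0$. In either case, let $\varrho$ be the square root that multiplies $C$ in $\mathcal M$. The functions $g=x^{\nu-1/2}\phi$ and $g_1=x^{1-2\nu}g'$ solve
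$$g'=x^{2\nu-1}g_1,\qquad g_1'=x^{1-2\nu}(zx^{2\gamma}-\lambda)g,\qquad(g,g_1)(0)=(c_2,2\nu c_1).$$
The coefficients are integrable, which gives existence, uniqueness and entire dependence. Gronwall's lemma for $|g|+\varrho^{-2\nu}|g_1|$ proves the estimate for $x\le1/\varrho$, with a polynomial in $\varrho$ in place of $\mathcal M$.

For $x\ge1/\varrho$, the energy $\mathsf e=|\phi'|^2+\varrho^2|\phi|^2$ satisfies $\mathsf e'\le C\varrho\,\mathsf e$ in the first case. In the second case, use $\mathsf e=|\phi'|^2+(|z|x^2+\varrho^2)|\phi|^2$. The identity $\big|z+|z|\big|=2|z|^{1/2}|\operatorname{Re}\sqrt z|$ gives
$$\mathsf e'\le(2x|\operatorname{Re}\sqrt z|+C\varrho)\,\mathsf e .$$
Integration proves the estimates.

Let $\mathsf F(x)$ be the matrix sending $\mathcal B\phi$ to $(\phi(x),\phi'(x))$. On each side of $0$, its determinant is a nonzero constant independent of $(\lambda,z)$. Choose a bump $\chi$ of integral one and width $|I|/4$, supported in $I$ at distance at least $|I|/4$ from $0$. Then
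$$\mathcal B\phi=\int\chi\,\mathsf F^{-1}(\phi,\phi')^{\mathsf T}dx.$$
Integrating the $\phi'$ term by parts defines $\mathcal T_I$. The second column of $\mathsf F^{-1}$ consists of solutions of (5), so the bound follows. ∎

No eigenfunction of $L$ vanishes on $\omega$. Indeed, by elliptic unique continuation it would vanish on one side of $\{x=0\}$. Each of its $Y$-modes would then have $\mathcal B\phi=0$, and so would vanish.

**Lemma 4.** Let $\tau=\Lambda'^{-1/3}$ and let $I$ be a fixed interval. If $f=1_{L\le\Lambda'}f$, then
$$\|f\|\le e^{C\Lambda'^{2/3}}\|\mathcal Be^{-tL}f\|_{L^2((0,\tau)\times Y)},$$
$$\|f\|\le e^{C\Lambda'^{2/3}+C\Lambda'^{(1+\gamma)/2}}\|e^{-tL}f\|_{L^2((0,\tau)\times I\times Y)}.$$

*Proof.* By Parseval's identity we may fix a $Y$-mode, of frequency $\xi$. Choose $\theta\ge0$ supported in $[0,1]$, of integral one, with $|\theta^{(k)}|\le C^{k+1}k^{3k/2}$. Put $\theta_\tau=\tau^{-1}\theta(\cdot/\tau)$ and $g=\int\theta_\tau(t)e^{-tA_\xi}f\,dt$. Then $\|f\|\le e^{\tau\Lambda'}\|g\|$.

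Since $\xi^2\||x|^\gamma g\|^2\le2\Lambda'\|g\|^2$, at least half of $\|g\|^2$ lies in $|x|<\ell$, where $\ell=\min(1,(4\Lambda'/\xi^2)^{1/(2\gamma)})$.

Let $F(\lambda)=\sum F_k\lambda^k$ be the map $\mathcal B\phi\mapsto\phi|_{(-\ell,\ell)}$ for (5) with $z=\xi^2$. By Lemma 3 and Cauchy's estimate, $\|F_k\|\le e^{C\sqrt{\Lambda'}}C^kk^{-2k}$. Checking on eigenfunctions gives
$$g|_{(-\ell,\ell)}=\int_0^\tau\Big(\sum_k\theta_\tau^{(k)}(t)F_k\Big)\mathcal Be^{-tA_\xi}f\,dt .$$
The sum has norm at most $e^{C\sqrt{\Lambda'}+C\tau^{-2}}$, which proves the first inequality. For the second, replace $F(\lambda)$ by $F(\lambda)\mathcal T_I(\lambda,\xi^2)$. This costs a factor $e^{C\xi}$, and $\xi\le C\Lambda'^{(1+\gamma)/2}$ by Lemma 2(a). ∎

## 4. The upper bounds in Theorem A

### 4.1 The case $\gamma<1$

Take $a=0$, and take $\eta$ so small that $\Lambda'^{(1+\gamma)/2}\le R$. Choose an open box $I\times J\subset\omega$ and put $g=1_{L\le\Lambda'}e^{-\delta L}f$. Lemma 4, (F2) and (2) give
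$$\|\Pi Wf\|\le\|g\|\le e^{CR}\|e^{-tL}g\|_{L^2((0,\tau)\times\omega)}\le e^{CR}\big(\mathcal O(f)+e^{-\Lambda/3}\|Wf\|\big).$$
So Proposition 1 applies for every $T>0$.

### 4.2 The case $\gamma=1$

Let $T>b^2/(2\mu)$. Choose $\ell>b$ with $a:=\ell^2/2<\mu T$. By Lemma 2(d), $a\Xi\le T'L+C$ for some $T'<T$. It remains to prove (3).

After increasing $N$, tameness gives the only geometric property we use.

> **(G)** For all small $\rho$ and every $y\in Y$, $\omega$ contains a box $I\times2J$. Here $I\subset(-\ell,\ell)$ has length $\rho^N$, $J$ is a ball of radius $\rho^N$ centred within $\rho$ of $y$, and $2J$ is its double.

By compactness, (G) also holds for any open set that meets every segment $(-\ell,\ell)\times\{y\}$.

Set $\eta=\nu/20$, $\alpha=1-\nu/2$ and $\alpha'=1-\nu/4$, so that $\frac12<\alpha<\alpha'<1-2\eta$. Fix an integer $m\ge(6a+22)/c_0$, and put
$$p=\lceil(a+3)R\rceil,\qquad d=p+mK\le CR.$$
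Since $\mathcal O(1_{L\le2R}f)\le e^{CR}\|e^{-TL}f\|$, we may assume that $f$ contains only modes with $\lambda>2R$.

By Sobolev embedding there is $N_1\ge2\gamma$ such that $\|\nabla v\|_\infty\le\Lambda^{N_1}\|v\|_\infty$ whenever $v=1_{\Xi\le\Lambda^{2\gamma}}v$. Put $\rho=\Lambda^{-N_1-1}$, $\epsilon=\rho^N\Lambda^{-2}$, and
$$S(\xi)=\Big(\frac{\sin\epsilon\xi}{\epsilon\xi}\Big)^{2d},\qquad G=S(\xi)\,e^{-a\sqrt{\xi^2+R^2}}\,e^{-\delta\lambda-\lambda^{\alpha'}}.$$
Then $0\le S\le1$, and $G\ge\frac12e^{-(a+1)R}W$ on the range of $\Pi$.

Write $f=\sum f_\iota\phi_\iota(x)e_\iota(y)$ in the joint eigenbasis. For any vectors $E_\iota\in\mathbb C^2$, Lemma 2(a) and Cauchy–Schwarz within each $Y$-mode give
$$\Big\|\sum f_\iota E_\iota e_\iota\Big\|_{L^2(Y)}\le C\sup_\iota\frac{\lambda_\iota|E_\iota|}{W_\iota}\,\|Wf\|.\tag{6}$$
Also $|\mathcal B\phi_\iota|\le\lambda_\iota^C$, because $\mathcal B$ is continuous for the graph norm of $A$.

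**Step 1. Reduction to one box.** Let $g=1_{L\le\Lambda'}Gf$. By Lemma 4 there is $t\in(0,1)$ such that $v_0=\mathcal Be^{-tL}g$ satisfies
$$\|g\|\le e^{C\Lambda'^{2/3}}\|v_0\|_{L^2(Y)}.$$
The frequencies of $v_0$ are at most $\Lambda^{2\gamma}$. Apply (G) at a point where $|v_0|$ is maximal. Then $|v_0|\ge\frac12\|v_0\|_\infty$ on $J$, so $\|v_0\|_{L^2(Y)}\le\Lambda^C\|v_0\|_{L^2(J)}$.

Put $v=\mathcal Be^{-tL}Gf$. Estimating $v-v_0$ by (6) and (2), we obtain
$$\|\Pi Wf\|\le e^{(a+3)R}\big(\|v\|_{L^2(J)}+Ce^{-\Lambda/3}\|Wf\|\big).\tag{7}$$
All estimates below are uniform in $t$ and in the box.

**Step 2. Interpolation.** For $z\notin(-\infty,-R^2]$, define
$$h(\lambda,z)=e^{-a\sqrt{z+R^2}}\,\mathcal T_I(\lambda,z),\qquad\Theta(\lambda)=e^{-(t+\delta)\lambda-\lambda^{\alpha'}}.$$
Then
$$v=\sum f_\iota\,S(\xi_\iota)\,\Theta(\lambda_\iota)\,\big(h(\lambda_\iota,\xi_\iota^2)\phi_\iota\big)\,e_\iota.\tag{8}$$

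Let $D=\{\operatorname{Re}\lambda\ge R+|\operatorname{Im}\lambda|^\alpha\}$. We have $\operatorname{Re}\sqrt{z+R^2}\ge|\operatorname{Re}\sqrt z|$, $a=\ell^2/2$ and $|I|\ge\Lambda^{-C}$. So Lemma 3 gives
$$\|h(\lambda,z)\|\le e^{C\sqrt{|\lambda|}}\qquad\big(\lambda\in D,\ z=O(|\lambda|^2)\big).\tag{9}$$

Let $Q(\lambda,z)=\sum_{l<d}Q_l(\lambda)z^l$ interpolate $h(\lambda,\cdot)$ at the following $d$ nodes:

- $0$, with multiplicity $p$;
- $\xi_1(\lambda)^2,\dots,\xi_K(\lambda)^2$, each with multiplicity $m$.

On $D$ we have $|\arg\lambda|\le\pi/2-c|\lambda|^{-\nu/2}$, whereas $\arg\xi_j(\lambda)=\arg\lambda+O(|\lambda|^{-\nu})$. The nodes therefore lie in a thin convex sector with vertex $0$, at an angle at least $c|\lambda|^{-\nu/2}$ from the negative axis. They have size $O(|\lambda|^2)$, and their convex hull is at distance more than $1/|\lambda|$ from the cut $(-\infty,-R^2]$.

By (F3), (9) and Cauchy's estimate, the divided differences of order $l$ are at most $|\lambda|^le^{C\sqrt{|\lambda|}}$. Hence the $Q_l$ are holomorphic near $D$, and
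$$\|Q_l(\lambda)\|\le|\lambda|^{4d}e^{C\sqrt{|\lambda|}}\qquad(\lambda\in D).\tag{10}$$
Split $v=v_Q+v_{h-Q}$ by writing $h=Q+(h-Q)$ in (8).

**Step 3. The polynomial part is observed.** The curve $\partial D$ is at distance at least $1$ from $[2R,\infty)$. For $\lambda\in\partial D$, the identity
$$(L-\lambda)^{-1}f=\int_0^Te^{\lambda s}e^{-sL}f\,ds+e^{\lambda T}(L-\lambda)^{-1}e^{-TL}f$$
therefore gives
$$\|(L-\lambda)^{-1}f\|_{L^2(\omega)}\le Ce^{T(R+|\lambda|^\alpha)}\mathcal O(f).$$

On $D$ we have $|\Theta|\le e^{-c|\lambda|^{\alpha'}}$. Cauchy's formula yields
$$v_Q=\sum_{l<d}S(\Xi)\Xi^{2l}u_l,\qquad u_l=\frac1{2\pi i}\int_{\partial D}\Theta(\lambda)Q_l(\lambda)(\lambda-L)^{-1}f\,d\lambda .$$
The operator $Q_l(\lambda)$ acts only in the variable $x\in I$, and $I\times2J\subset\omega$. Using (10) and $\alpha'>\alpha>\frac12$,
$$\|u_l\|_{L^2(2J)}\le e^{CR}\mathcal O(f)\int_0^\infty s^{4d}e^{-cs^{\alpha'}}ds\le\Lambda^{CR}\mathcal O(f).$$
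For $l<d$, the function $S(\xi)\xi^{2l}$ is even, integrable and bounded by $\epsilon^{-2d}\le\Lambda^{CR}$. It has exponential type $2d\epsilon<\rho^N$. By (F1),
$$\|v_Q\|_{L^2(J)}\le\Lambda^{CR}\mathcal O(f).\tag{11}$$

**Step 4. The error.** By (6), (7) and (11), estimate (3) follows if every normalized mode with $\lambda>2R$ satisfies
$$\mathcal R:=\frac{\lambda\,\Theta(\lambda)\,|(h-Q)(\lambda,\xi^2)\phi|}{W}\le e^{-(a+4)R}.\tag{12}$$

The nodes and $\xi^2$ now lie in $[0,C\lambda^2]$. Apply (F3), with Cauchy's estimate on discs of radius $R^2$:
$$\|(h-Q)(\lambda,\xi^2)\|\le e^{C\sqrt\lambda}\,(\xi/R)^{2p}\prod_{j\le K}|\xi^2-\xi_j(\lambda)^2|^m.$$
Each difference is at most $\lambda^3$. Since $K\log K=o(R)$, we also have $\lambda^{3mK+1}e^{C\sqrt\lambda-\lambda^{\alpha'}}\le e^R$. Thus
$$\mathcal R\le e^{R+a\xi}(\xi/R)^{2p}.\tag{13}$$
If $\xi\le R/e$, this gives (12) by the choice of $p$.

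If $\xi>R/e$, the right side of (13) is at most $e^{(3a+10)\xi}$. In this range we gain an additional factor $e^{-(6a+22)\xi}$, for one of two reasons.

- Suppose $\lambda\le K\xi$. Then $\lambda\le\xi^{3/2}$, and Lemma 2(d) provides $j\le K$ with $|\xi^2-\xi_j(\lambda)^2|\le\lambda^3e^{-c_0\xi}$. We gain $e^{-mc_0\xi}$.
- Suppose $\lambda>K\xi$. Then $\lambda>KR/e>\Lambda'$. By the definition of $W$ we gain $e^{-\delta\lambda/2}\le e^{-\delta K\xi/2}$, and $\delta K\to\infty$.

In both cases $\mathcal R\le e^{-3(a+4)\xi}\le e^{-(a+4)R}$. This proves (12), hence (3) and (1). ∎

### 4.3 The case $\gamma>1$, $b=0$

Repeat §4.2 with $a=0$, $d=p$ and any $T>0$. Tameness now gives (G) with $I\subset(-2\rho,2\rho)$. Step 1 is unchanged.

By Lemma 3, $h=\mathcal T_I$ satisfies $\|h\|\le e^{C\sqrt{|\lambda|}}$ for $\lambda\in D$ and $|z|\le\rho^{-2}$. Let $Q$ be its Taylor polynomial in $z$ of degree less than $p$. Then (10) holds, so Step 3 is unchanged.

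If $\lambda\le\Lambda'$, then $\rho\xi\le1/\Lambda$, so $\|h-Q\|\le2\Lambda^{-2p}e^{C\sqrt\lambda}$. If $\lambda>\Lambda'$, then
$$|(h-Q)\phi|\le|\mathcal B\phi|+\|Q\|\le\lambda^{CR}e^{C\sqrt\lambda},$$
and (2) applies. In both cases (12) holds. ∎

## 5. The lower bounds in Theorem A

Let $b>0$. Assume either that $\gamma>1$, or that $\gamma=1$ and $T<b^2/(2\mu)$. We disprove (1).

For each $0<\ell<b$ there are an interior point $y_0$ and a small $r>0$ with
$$\omega\subset\{|x|>\ell\}\cup\{\operatorname{dist}(y,y_0)>2r\}.$$
The first set is empty if $\ell\ge1$. By Lemma 2(b), we can choose $\ell$ and $0<\kappa<\kappa'<\ell^{1+\gamma}/(1+\gamma)$ so that $T\lambda(\xi)\le\kappa\xi$ for large real $\xi$.

Choose $\theta<\pi/2$ with $r\tan\theta\ge4\kappa'$. Take $\xi_0$ so large that, on the $1$-neighbourhood of the sector $\xi_0+\{|\arg|\le\theta\}$, Lemma 2(b) applies and $\operatorname{Re}\lambda(\xi)\ge0$. Let $\chi$ be a smooth cutoff, equal to $0$ below $\xi_0-1$ and to $1$ above $\xi_0$. With $\epsilon=r/\pi$ and a large integer $k$, put
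$$g_k(\xi)=\exp\Big(\kappa\xi-\epsilon\xi\log\frac{\xi}{ek}\Big),\qquad F_t(\xi)=\chi(\xi)g_k(\xi)e^{-t\lambda(\xi)}P(\xi).$$
Set $\epsilon'=\epsilon e^{-(\kappa'-\kappa)/\epsilon}<\epsilon$. The maximum of $g_k(\xi)e^{-\kappa'\xi}$ over $\xi>0$ is $e^{\epsilon'k}$. Hence, for $\operatorname{Re}\xi>0$,
$$|g_k(\xi)|\le g_k(\operatorname{Re}\xi)e^{r|\operatorname{Im}\xi|/2}\le e^{\epsilon'k+\kappa'\operatorname{Re}\xi+r|\operatorname{Im}\xi|/2}.\tag{14}$$

Let $\varphi$ be the indicator of $B(y_0,r)$, and let $u(t)=F_t(\Xi)\varphi$. This is a function on $Y$ with values in the Hilbert–Schmidt operators on $L^2(-1,1)$. Applied to any fixed vector, it gives a solution of $\partial_tu+Lu=0$. Summing over an orthonormal basis, (1) would imply the same inequality for $u$ with Hilbert–Schmidt norms.

*The final state.* Since $\varphi\notin H^1$, infinitely many $k$ satisfy $\|1_{[k,k+1)}(\Xi)\varphi\|\ge k^{-2}$. For those $k$,
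$$\|u(T)\|\ge ck^{-2}e^{\epsilon k}.$$

*The region $|x|>\ell$.* By Lemma 2(c), Parseval's identity and (14), the norm of $u(t)$ there is at most $Ce^{\epsilon'k}$.

*The region $\operatorname{dist}(y,y_0)>2r$.* By (F1), there we have
$$u(t)=\frac2\pi\int_r^\infty\widehat F_t(s)\cos(s\Xi)\varphi\,ds,\qquad\widehat F_t(s)=-s^{-2}\int_0^\infty F_t''(\xi)\cos(s\xi)\,d\xi .$$
In the last integral, the part $\xi\le\xi_0$ is $O(k^C)$. In the rest, split the cosine into $e^{\pm is\xi}$ and rotate the contours to $\xi_0+e^{\pm i\theta}\mathbb R_+$. This is allowed because $g_k$ decays superexponentially in the sector. By (14) and Cauchy's estimate, the integrands on these rays are at most $Ce^{\epsilon'k-r|\operatorname{Im}\xi|/4}$ when $s\ge r$. So the norm of $u(t)$ in this region is also at most $Ce^{\epsilon'k}$.

These bounds are uniform for $t\in[0,T]$. Since $\epsilon'<\epsilon$, (1) fails. Theorem A is proved. ∎

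**Remark.** Tameness cannot simply be omitted. Let $\gamma=1$, and choose balls centred on a dense sequence, so small that no finite union of their closures projects onto $Y$. The union of the first $k$ balls has $T_*=\infty$, so some $f_k$ violates (1) for it with $T=C=k$. Choose the later radii so small that this violation persists. The full union then has $b=0$ and $T_*=\infty$.

## 6. Proof of Theorem B

We have $L^2(M)=\bigoplus\mathcal H_{p,q}$, where $\mathcal H_{p,q}$ consists of the harmonic polynomials of bidegree $(p,q)$; see [F]. On $\mathcal H_{p,q}$,
$$-iZ=p-q,\qquad L=4pq+2n(p+q).$$
Take $\Xi=|Z|$, so that $2n\Xi\le L$. Eigenfunctions are real analytic, so none vanishes on $\omega$.

The fields $X_{ij}=z_j\partial_{\bar z_i}-z_i\partial_{\bar z_j}$ are complexified rotations. They map $\mathcal H_{p,q}$ to $\mathcal H_{p+1,q-1}$, and the eigenvalues of the Kohn Laplacian [F] give
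$$\sum_{i<j}\|X_{ij}g\|^2=q(p+n)\|g\|^2\qquad(g\in\mathcal H_{p,q}).\tag{15}$$

**Lower bound.** Suppose $e^{-2nT}>r(\overline\omega)$. Then some holomorphic polynomial $F$ satisfies $|F|\le1$ on $[0,1]\overline\omega$ and $|F(w)|>1$ at a point with $|w|<e^{-2nT}$. The functions $F(e^{-2nt}z)^k$ solve the heat equation and are bounded by $1$ on $(0,T)\times\omega$. By subharmonicity, their norms at time $T$ tend to infinity with $k$. So (1) fails.

**Upper bound.** Let $E\subset\omega$ be compact with $r(E)>e^{-2nT}$. Choose $\sigma<1$ and $a<2nT$ with $e^{-a}=\sigma r(E)$, and an open set $\omega'$ with $E\subset\omega'\Subset\omega$. We prove (3) with $\eta=1/20$. Write
$$\mathcal E=\mathcal O(f)+e^{-\Lambda/3}\|Wf\|.$$

*Step 1. Local operators.* The operators $P_j^\pm=\frac14L\pm(j+\frac n2)iZ-j(j+n)$ act on $\mathcal H_{p,q}$ by the integers
$$P_j^+=(q-j)(p+j+n),\qquad P_j^-=(p-j)(q+j+n).$$
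With $\epsilon=\Lambda^{-2}$, put
$$P=\prod_{0\le j<K}P_j^+P_j^-,\qquad S=\Big(\frac{\sin\epsilon\xi}{\epsilon\xi}\Big)^{2K+2},\qquad G=S\,(1+L)^{-2K-1}e^{-\delta L}.$$
We claim that every subproduct $Q$ of $P$ satisfies
$$\|e^{-tL}QGf\|_{L^2(\omega')}\le e^R\mathcal O(f)\qquad(t\ge0).\tag{16}$$

Indeed, $Q$ is a polynomial of degree at most $2K$ in $1+L$ and $Z$, whose coefficients have total size at most $(CK^2)^{2K}$. For $l\le2K$, the operator $Z^lS$ has norm at most $\epsilon^{-2K}$. It is a superposition of rotations by angles at most $(2K+2)\epsilon$, and these keep $\omega'$ inside $\omega$. For $l\ge1$,
$$(1+L)^{-l}=\int_0^\infty\frac{s^{l-1}e^{-s}}{(l-1)!}\,e^{-sL}\,ds,$$
and the kernel has $L^1$ and $L^\infty$ norms at most one. Finally, $\|e^{-sL}f\|\le\mathcal O(f)$ for $s\ge T$. Since $K\log\Lambda=o(R)$, (16) follows.

*Step 2. High branches.* The function $PGf$ contains only modes with $p,q\ge K$, and these satisfy $\xi\le p+q\le\lambda/(2K)$. By (2), its part with $\lambda>\Lambda'$ has norm at most $e^{-\Lambda/3}\|Wf\|$. The rest has degree at most $\Lambda'/K\le R$. So (F2), applied on the round sphere, and (16) give
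$$\|PGf\|\le e^{CR}\mathcal E.\tag{17}$$

*Step 3. Low branches.* Fix $0\le k<K$, and let $Q$ be $P$ with the factor $P_k^+$ omitted. Then $Q$ vanishes except on two sets of modes:

- those with $p,q\ge K$, where $|Q|\le|P|$;
- those with $p\ge K$ and $q=k$, where $|Q|\ge1$.

Let $g=\sum_pg_p$, with $g_p\in\mathcal H_{p,k}$, be the part of $QGf$ of the second kind. By (16) and (17),
$$\|e^{-tL}g\|_{L^2(\omega')}\le e^{CR}\mathcal E\qquad(t\ge0).\tag{18}$$

Let $X$ be a product of $k$ of the fields $X_{ij}$. Then $F=\sum_pXg_p$ is a holomorphic polynomial, and $Xg_p$ has degree $p+k$. On $\mathcal H_{p,k}$ we have $\lambda=(4k+2n)(p+k)-4k^2$. Therefore
$$F(e^{-(4k+2n)t}z)=e^{-4k^2t}\,Xe^{-tL}g(z)\qquad(z\in M,\ t\ge0).\tag{19}$$

Fix a radial bump $\chi$ on $\mathbb C^{n+1}$, of integral one and Gevrey class $2$, with $\sigma E+\operatorname{supp}\chi\subset(0,1)\omega'$. For $w\in E$ and $0<s\le1$, the mean value property gives
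$$F(s\sigma w)=\int F(s\zeta)\,\chi(\zeta-\sigma w)\,d\zeta .$$
Insert (19) in polar coordinates and integrate $X$ by parts on each sphere. The derivatives of $\chi$ cost at most $C^{k+1}k^{2k}\le e^R$. By (18), $|F|\le e^{CR}\mathcal E$ on $\sigma[0,1]E$.

By the definition of $r(E)$, the same bound holds for $|z|\le e^{-a}$. Hence
$$\sum_pe^{-2a(p+k)}\|Xg_p\|^2\le e^{CR}\mathcal E^2.$$
Sum over the at most $C^k$ products $X$. By (15), $\sum_X\|Xg_p\|^2\ge\|g_p\|^2$. Since $p+k=\xi+2k$, we obtain
$$\|e^{-a\Xi}g\|\le e^{CR}\mathcal E.\tag{20}$$
Complex conjugation treats the modes with $p=k$ and $q\ge K$.

*Step 4. Conclusion.* On the range of $\Pi$ we have $\max(p,q)\ge K$, because $K^2=o(\Lambda)$. There we also have $G\ge e^{-R-\delta\lambda}$. Adding (17) and the $2K$ estimates (20) gives $\|\Pi Wf\|\le e^{CR}\mathcal E$, which implies (3). Proposition 1 completes the proof. ∎

## References

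- [AC] J. Aguilar, J.-M. Combes, *A class of analytic perturbations for one-body Schrödinger Hamiltonians*, Comm. Math. Phys. 22 (1971).
- [ABM] D. Allonsius, F. Boyer, M. Morancey, *Analysis of the null controllability of degenerate parabolic systems of Grushin type via the moments method*, J. Evol. Equ. 21 (2021).
- [BC] K. Beauchard, P. Cannarsa, *Heat equation on the Heisenberg group: observability and applications*, J. Differential Equations 262 (2017).
- [BCG] K. Beauchard, P. Cannarsa, R. Guglielmi, *Null controllability of Grushin-type operators in dimension two*, J. Eur. Math. Soc. 16 (2014).
- [BDE] K. Beauchard, J. Dardé, S. Ervedoza, *Minimal time issues for the observability of Grushin-type equations*, Ann. Inst. Fourier 70 (2020).
- [BMM] K. Beauchard, L. Miller, M. Morancey, *2D Grushin-type equations: minimal time and null controllable data*, J. Differential Equations 259 (2015).
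- [BP] U. Boscain, D. Prandi, *The Laplace–Beltrami operator on conic and anticonic-type surfaces*, arXiv:1305.5271.
- [BHT] V. Boulard, A. Hayat, E. Trélat, *Minimal time for heat observability on almost-Riemannian surfaces*, arXiv:2610.16568.
- [DKR] J. Dardé, A. Koenig, J. Royer, *Null-controllability properties of the generalized two-dimensional Baouendi–Grushin equation with non-rectangular control sets*, Ann. H. Lebesgue 6 (2023).
- [DK] M. Duprez, A. Koenig, *Control of the Grushin equation: non-rectangular control region and minimal time*, ESAIM Control Optim. Calc. Var. 26 (2020); arXiv:1807.01241.
- [F] G. B. Folland, *The tangential Cauchy–Riemann complex on spheres*, Trans. Amer. Math. Soc. 171 (1972).
- [JL] D. Jerison, G. Lebeau, *Nodal sets of sums of eigenfunctions*, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999.
- [K] A. Koenig, *Non-null-controllability of the Grushin operator in 2D*, C. R. Math. 355 (2017).
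- [LR] G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. Partial Differential Equations 20 (1995).
- [LL] P. Lissy, T. Lourme, *Null controllability of the 1D heat equation with interior inverse square potential*, arXiv:2505.07302.
- [M] M. Morancey, *Approximate controllability for a 2D Grushin equation with potential having an internal singularity*, arXiv:1306.5616.
- [V1] R. Vanlaere, *Observability properties of the singular Grushin equation*, arXiv:2602.08044.
- [V2] R. Vanlaere, *Minimal time of null-controllability of the multi-dimensional singular Grushin equation*, arXiv:2611.19661.
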